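\documentclass[10pt]{article}
\usepackage{fullpage}
\usepackage{amsmath}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\Id}{{\mathbb I}}
\newcommand{\md}{\,{\rm d}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\co}{{\rm co}(n)}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cV}{{\cal V}}
\newcommand{\bj}{{\bf j}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\epf}{\hfill$\Box$\bigskip}

\title{Concentration effects and unbounded minimizers of strongly polyconvex integrals}
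\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that minimizers of smooth, autonomous, strongly polyconvex integrals with quadratic growth and bounded second derivatives can be unbounded in three dimensions. For convex integrals this is impossible below dimension five. More precisely, for every $n\ge2$ and every $0<\gamma<n/2$ we find such an integral whose unique minimizer, for smooth Dirichlet data on a ball, has a gradient of size $|x|^{-\gamma}$. Hence planar minimizers need not be Lipschitz, and no H\"older exponent in the plane and no integrability exponent above $2$ is valid for the whole class. For $n\ge 3$ the set where a minimizer is discontinuous can have any Hausdorff dimension less than $n$. The integrand is obtained by the Hahn--Banach theorem from a cone of matrices which carries neither oscillations nor concentrations.
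\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain. We consider minimizers of
\begin{equation}\label{I}
I(u):=\int_\Omega F(\nabla u(x))\md x\ ,\qquad u\in W^{1,2}(\Omega;\R^m)\ ,
\end{equation}
where $F\in C^\infty(\R^{m\times n})$ satisfies, for some $c,C>0$ and all $X\in\R^{m\times n}$,
\begin{equation}\label{growth}
c|X|^2\le F(X)\le C(1+|X|^2)\ ,\qquad |D^2F(X)|\le C\ ,
\end{equation}
and is strongly quasiconvex, i.e.,
\begin{equation}\label{sqc}
\int_\Omega \big(F(X+\nabla\varphi)-F(X)\big)\md x\ge c\int_\Omega|\nabla\varphi|^2\md x\quad\mbox{for all }\varphi\in W^{1,2}_0(\Omega;\R^m)\ .
\end{equation}
Evans \cite{evans} proved that minimizers are smooth outside a closed null set; see also \cite{af}. The Hausdorff dimension of this set is less than $n$. This was shown by Kristensen and Mingione \cite{km} for Lipschitz minimizers and recently by De Filippis, Kristensen, Mingione, and Strong \cite{dkms} without the Lipschitz assumption. These results leave open whether $u$ itself is continuous, or even bounded, across the singular set. The basic information in this direction is due to Giaquinta and Giusti \cite{gg}: $\nabla u\in L^q_{\rm loc}$ for some $q>2$ depending on $F$. It yields H\"older continuity if $n=2$, but it uses only the growth of $F$, and not its smoothness or its independence of $x$ and $u$.

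For uniformly convex $F$ these further properties give much more. The Euler--Lagrange system can be differentiated, so that $u\in W^{2,q}_{\rm loc}$ for some $q>2$. Consequently, minimizers are smooth if $n=2$ and continuous if $n\le4$; see \cite{giusti}. The first singular minimizer of a smooth uniformly convex integral is due to Ne\v{c}as \cite{necas}. \v{S}ver\'ak and Yan \cite{sy} found non-Lipschitz minimizers for $n=3$ and unbounded ones for $n=5$. The classical discontinuous examples in dimension three, due to De Giorgi \cite{degiorgi} and to Giusti and Miranda \cite{gm}, have integrands depending on $x$ or $u$, and the energies in Ball's theory of cavitation \cite{cav} violate \eqref{growth}. The wild solutions of \cite{ms,sz} are critical points but not minimizers. The closest result to ours is that of Guerra and Tione \cite{gt}, who recently constructed a map $\R^2\to\R^6$ which is the unique minimizer of a smooth strongly polyconvex integral and is Lipschitz but not $C^1$. As far as we know, it has remained open whether \eqref{growth} and \eqref{sqc} force minimizers to be continuous for $n=3,4$, or locally Lipschitz for $n=2$.

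Scaling shows what is at stake. Let $u$ be positively homogeneous of degree $1-\gamma$, smooth away from the origin, and not affine. Then $u\in W^{2,2}_{\rm loc}$ requires $\gamma<n/2-1$, while $u$ is unbounded only if $\gamma>1$. This is the origin of the dimension five in the convex case. On the other hand, $u\in W^{1,2}_{\rm loc}$ as long as $\gamma<n/2$. The endpoint $\gamma=n/2$ is the exponent at which $u$ is invariant under
\begin{equation}\label{conc}
u\mapsto k^{n/2-1}u(k\,\cdot)\ ,
\end{equation}
the scaling which generates concentrations of $|\nabla u|^2$. We prove that concentration is the only obstruction: every rate $0<\gamma<n/2$ occurs for a minimizer, even with a strongly polyconvex $F$. In particular, both questions above have a negative answer.

Our argument shares some tools with the method of Kru\v{z}\'{\i}k \cite{kruzik}, which extends that of Fonseca, M\"uller, and Pedregal \cite{fmp} up to the boundary. There, concentrations produced by \eqref{conc} are recorded as measures on the sphere at infinity, and the convex set of these measures is put in duality with homogeneous integrands by the Hahn--Banach theorem. We use measures of the same kind and a finite-dimensional separation argument in order to produce the integrand. We first build a map whose gradient takes values in a cone $K$. Then we show that the $2\times2$ minors exclude all nontrivial oscillation and concentration measures on $K$. Finally, we separate $K$ from the remaining matrices by a homogeneous polyconvex function. The exclusion rests on a quadratic null Lagrangian with a positive flux, which exists precisely because $\gamma<n/2$. Null Lagrangians were used to construct singular minimizers in \cite{sy}. Testing a measure with a minor of the deviation from its mean is a standard device of compensated compactness; cf.~\cite{sverak}. The additional variable $y$ in Section~\ref{sec:cone} imitates the solenoid construction from dynamics \cite{smale}.

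\subsection{Basic notation}
We write $B(x,r)$ for an open ball and $B_r:=B(0,r)$. Matrices carry the Euclidean norm, $\Id$ is the identity matrix, and $\Sp$ is the unit sphere of $\R^{m\times n}$. A {\it cone} is a set invariant under multiplication by positive numbers. A function $G$ is {\it homogeneous} if $G(tX)=t^2G(X)$ for all $t>0$. We write $f\approx g$ if $f/g$ lies between two positive constants. We say that $u$ is the {\it unique minimizer} of $I$ if $I(u)<I(v)$ for all $v\in u+W^{1,2}_0(\Omega;\R^m)$, $v\neq u$.

\subsection{Polyconvex functions}
Let $M_2(X)$ be the list of all $2\times2$ minors of $X$ and put $M(X):=(X,M_2(X))\in\R^d$. By a {\it null Lagrangian} we always mean a linear combination $N$ of $2\times2$ minors. It is a quadratic form, and $\int_\Omega N(\nabla u)\md x$ depends only on the trace of $u\in W^{1,2}$. We call $F$ {\it polyconvex} if $F=g\circ M$ for a convex $g:\R^d\to\R$; this is a special case of Ball's notion \cite{ball}. We call $F$ {\it $c$-polyconvex} if $F-c|\cdot|^2$ is polyconvex. By Jensen's inequality, such an $F$ satisfies \eqref{sqc}.

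For $X,X'\in\R^{n\times n}$ put
$$
\sigma(X,X'):=\tr X\,\tr X'-\tr(XX')\ ,\qquad \sigma(X):=\sigma(X,X)\ .
$$
The first expression is a null Lagrangian of the $2n\times n$ matrix formed by $X$ and $X'$, and the second is a null Lagrangian of $X$. Let $\co:=\{t\Id+W;\ t\in\R,\ W^T=-W\}$. As $\sigma(t\Id+W)=n(n-1)t^2+|W|^2$, we have
\begin{equation}\label{sigma}
\sigma(X)\ge|X|^2\ \mbox{ for }X\in\co\ ,\qquad \sigma(X,\Id)=(n-1)\tr X\ \mbox{ for all }X\ .
\end{equation}
We will use the vector field $\kappa(x):=x_1x-\frac12|x|^2e_1$. The map
\begin{equation}\label{kappa}
x\mapsto\nabla\kappa(x)=x_1\Id+x\otimes e_1-e_1\otimes x
\end{equation}
is linear, injective, and has values in $\co$.

Polyconvex functions will be glued by a regularized maximum. Fix an even convex $\beta\in C^\infty(\R)$ with $\beta(s)=|s|$ for $|s|\ge1$, and set
$$
\mu(s,t,\tau):=\frac12\Big(s+t+\tau\beta\Big(\frac{s-t}{\tau}\Big)\Big)\ \mbox{ for }\tau>0\ ,\qquad\mu(s,t,0):=\max(s,t)\ .
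$$
This function is convex, positively $1$-homogeneous, and smooth for $\tau>0$. It is nondecreasing in each variable because $|\beta'|\le1$ and $\beta(s)-s\beta'(s)\ge0$. Moreover,
\begin{equation}\label{mu}
\max(s,t)\le\mu(s,t,\tau)\le\max(s,t)+\tau\ ,\qquad \mu(s,t,\tau)=\max(s,t)\ \mbox{ if }|s-t|\ge\tau\ ,
\end{equation}
and $\mu(s+r,t+r,\tau)=\mu(s,t,\tau)+r$. These properties immediately give the following lemma.

\begin{lemma}\label{glue}
Let $c\ge0$. If $G_1,G_2$ are $c$-polyconvex and $\tau:\R^{m\times n}\to[0,+\infty)$ is convex, then $\mu(G_1,G_2,\tau)$ is $c$-polyconvex.
\end{lemma}

\subsection{Compactification by the sphere}
We compactify $\R^{m\times n}$ by means of $Y\mapsto Y/(1+|Y|)$, which adds a copy of $\Sp$ at infinity. If $G$ is continuous and homogeneous, then $G/(1+|\cdot|^2)$ extends continuously, with the value $G(Y)$ at the point at infinity $Y\in\Sp$.

Let $K$ be a closed cone. A {\it DiPerna--Majda pair} on $K$ (cf.~\cite{dm,kruzik}) consists of a probability measure $\nu$ on $K$ with a finite second moment and a finite nonnegative measure $\nu^\infty$ on $K\cap\Sp$. They describe oscillations and concentrations, respectively. The {\it barycenter} of the pair is
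$$
\Big(\int Y\md\nu\ ,\ \int M_2\md\nu+\int M_2\md\nu^\infty\Big)\in\R^d\ .
$$
If the barycenter equals $M(X)$, then for every null Lagrangian $N$
\begin{equation}\label{bary}
N(X)=\int N\md\nu+\int N\md\nu^\infty\ ,\quad\mbox{ and so }\quad \int N(Y-X)\md\nu(Y)+\int N\md\nu^\infty=0\ .
\end{equation}

\begin{lemma}\label{closure}
Suppose that some null Lagrangian $N_0$ is positive on $K\setminus\{0\}$. Then every point of the closed convex hull of $M(K)$ is the barycenter of a DiPerna--Majda pair on $K$.
\end{lemma}

\pf
Let $\nu_k$ be finitely supported probability measures on $K$ such that $\int M\md\nu_k$ converges to the given point. Since $N_0\approx|\cdot|^2$ on $K$, the measures $(1+|Y|^2)\nu_k$ are bounded. A subsequence converges weakly* on the closure of $K$ in the compactification. Write the limit as $(1+|Y|^2)\nu$ on $K$ and as $\nu^\infty$ at infinity. It remains to test the convergence with $1$, $Y$, and $M_2(Y)$, each divided by $1+|Y|^2$. The first two quotients vanish at infinity.
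\epf

\section{Main results}

From now on $\Omega:=B_1\subset\R^n$. We call $F\in C^\infty(\R^{m\times n})$ {\it regular} if it satisfies \eqref{growth} and is $c$-polyconvex for some $c>0$. In the following three theorems $m=m(n)$ depends only on $n$.

\begin{theorem}\label{point}
Let $n\ge2$ and $0<\gamma<n/2$. There are a regular $F$ and $u\in W^{1,2}(\Omega;\R^m)$, smooth in $\bar\Omega\setminus\{0\}$, such that $u$ is the unique minimizer of $I$ and
$$
|u(x)|\approx|x|^{1-\gamma}\ ,\qquad|\nabla u(x)|\approx|x|^{-\gamma}\ .
$$
In particular, for a suitable choice of $\gamma$:

(i) if $n\ge3$, then $u$ is unbounded;

(ii) if $n=2$ and $\alpha\in(0,1]$ is given, then $u\notin C^{0,\alpha}_{\rm loc}(\Omega;\R^m)$;

(iii) if $n\ge2$ and $q>2$ is given, then $u\notin W^{1,q}_{\rm loc}(\Omega;\R^m)$.
\end{theorem}

The blow-up is not confined to isolated points.

\begin{theorem}\label{cantor}
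Let $n\ge3$, $0<s<n-2$, and $1<\gamma<(n-s)/2$. There are a compact set $S\subset\Omega$ of Hausdorff dimension $s$, a regular $F$, and $u\in W^{1,2}(\Omega;\R^m)$, smooth in $\bar\Omega\setminus S$, such that $u$ is the unique minimizer of $I$ and
$$
|u(x)|\approx\dist(x,S)^{1-\gamma}\ ,\qquad|\nabla u(x)|\approx\dist(x,S)^{-\gamma}\ .
$$
\end{theorem}

\begin{theorem}\label{dense}
Let $n\ge3$ and $0<s<n$. There are a compact set $S\subset\Omega$ of Hausdorff dimension $s$, a regular $F$, and $u\in W^{1,2}(\Omega;\R^m)$, smooth in $\bar\Omega\setminus S$, such that $u$ is the unique minimizer of $I$ and is essentially unbounded in every neighborhood of every point of $S$.
\end{theorem}

\begin{remark}
{\rm (i) The bound $\gamma<n/2$ in Theorem~\ref{point} is forced by $\nabla u\in L^2$. In Theorem~\ref{cantor}, no point of $S$ is a Lebesgue point of $u$. Since $\nabla u\in L^q_{\rm loc}$ for some $q>2$ by \cite{gg}, such points always form a set of dimension less than $n-2$. Thus the bound $s<n-2$ is optimal, too. Theorem~\ref{dense} should be compared with the estimate of the singular set in \cite{dkms}.

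\noindent
(ii) The number $m(n)$ given by the proof is large, and we have not tried to reduce it. The case $m=n$, which is relevant to elasticity, is not settled here.}
\end{remark}

\section{From cones to integrands}

In this section we give conditions under which the far part of a cone consists of minimum points of a smooth strongly polyconvex function.

\begin{definition}\label{rigid}
A closed cone $K\subset\R^{m\times n}$, $K\ne\{0\}$, is called rigid if the following three conditions hold.

(K1) $K\setminus\{0\}$ is contained in a cone $\Sigma\subset\R^{m\times n}\setminus\{0\}$ which is a smooth embedded submanifold.

(K2) For every $A\in K\setminus\{0\}$ there is a null Lagrangian $N_A$ which is positive at all nonzero points of $K-A$, of $K$, and of the tangent space $T_A\Sigma$.

(K3) If $M(X)$ is the barycenter of a DiPerna--Majda pair on $K$, then $X\in K$.
\end{definition}

\begin{proposition}\label{integrand}
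Let $K$ be rigid. There are $c>0$, a null Lagrangian $N$, and a $c$-polyconvex $F\in C^\infty(\R^{m\times n})$ with bounded second derivatives such that
$$
F\ge0\ ,\qquad F=0\ \mbox{ on }K\cap\{|Y|\ge2\}\ ,\qquad F+N\ge c|\cdot|^2\ .
$$
\end{proposition}

Throughout this section $K$ is rigid, and $N_0$ is a fixed null Lagrangian which is positive on $K\setminus\{0\}$; it exists by (K2). For $\delta>0$ we consider the closed cone
$$
K_\delta:=\{Y\in\R^{m\times n};\ \dist(Y,K)\le\delta|Y|\}\ .
$$
We first separate $K$ from the matrices which are far from it.

\begin{lemma}\label{far}
For every $\delta>0$ there are $\eta>0$ and a homogeneous polyconvex function $G_0$, smooth away from $0$, such that $G_0\le-\eta|\cdot|^2$ on $K$ and $G_0\ge\eta|\cdot|^2$ outside $K_\delta$.
\end{lemma}

\pf
Let $X\in\Sp\setminus K$. By (K3) and Lemma~\ref{closure}, $M(X)$ is not in the closed convex hull of $M(K)$. The Hahn--Banach theorem gives an affine function $p$ of $M(Y)$ with $p(X)>0$ and $p\le0$ on $K$. After subtracting a small positive multiple of $1+N_0$, we still have $p(X)>0$, and $p(Y)\le-\eta_X(1+|Y|^2)$ on $K$ for some $\eta_X>0$. As $0\in K$, we can write $p(Y)=-\alpha+\ell\cdot Y+N(Y)$ with $\alpha>0$, $\ell\in\R^{m\times n}$, and a null Lagrangian $N$. The function
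$$
\sup_{t>0}t^2p(Y/t)=\frac{\max(\ell\cdot Y,0)^2}{4\alpha}+N(Y)
$$
is homogeneous, positive at $X$, and at most $-\eta_X|Y|^2$ on $K$. Replace $\max(\ell\cdot Y,0)$ by the nonnegative convex function $\frac12\big(\ell\cdot Y+\sqrt{(\ell\cdot Y)^2+\varepsilon|Y|^2}\big)$. For small $\varepsilon>0$ we obtain a homogeneous polyconvex function $G^X$, smooth away from $0$, which is positive at $X$ and negative on $K\cap\Sp$.

If the compact set $\{Y\in\Sp;\ \dist(Y,K)\ge\delta\}$ is empty, take $G_0:=-N_0$. Otherwise there are finitely many functions $G^X$ whose maximum is positive on this set and negative on $K\cap\Sp$. Combine them successively by $\mu(\cdot,\cdot,\varepsilon|Y|^2)$. By \eqref{mu} and Lemma~\ref{glue}, the result has the required properties if $\varepsilon$ is small.
\epf

Close to $K$ we use the homogeneous function $P:=\dist(\cdot,\Sigma)^2$. By (K1), it is smooth in a neighborhood of $K\setminus\{0\}$ and vanishes to second order on this set. If $A\in K\setminus\{0\}$, then $\frac12D^2P(A)$ is the orthogonal projection onto $(T_A\Sigma)^\perp$.

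\begin{lemma}\label{near}
There are $\delta,c,b>0$ and a finite set of null Lagrangians with the following property. The function $P$ is smooth near $K_\delta\setminus\{0\}$, and for each $X\in K_\delta\setminus\{0\}$ there is $N$ in this finite set such that
$$
S_X(Y):=P(X)+DP(X)\cdot(Y-X)-N(Y-X)+c|Y-X|^2
$$
satisfies
\begin{equation}\label{support}
S_X(Y)\le P(Y)-c|Y-X|^2\ \mbox{ for }Y\in K_\delta\ ,\qquad S_X(Y)\le b|Y|^2\ \mbox{ for all }Y\in\R^{m\times n}\ .
\end{equation}
\end{lemma}

\pf
By homogeneity it suffices to consider $|X|=1$. Fix $A\in K\cap\Sp$. Since $N_A$ is positive definite on the kernel of $D^2P(A)\ge0$, we may multiply it by a small positive number so that $\frac12D^2P(A)+N_A$ is positive definite. Put
$$
T(X,Y):=P(Y)-P(X)-DP(X)\cdot(Y-X)+N_A(Y-X)\ .
$$
By Taylor's formula, there are $r,c_A>0$ such that $T(X,Y)\ge c_A|Y-X|^2$ for $X,Y\in B(A,r)$.

The quotient $T(X,Y)/(1+|Y|^2)$ is continuous for $X$ near $A$ and $Y$ in the compactification, and it equals $P(Y)+N_A(Y)$ at a point at infinity $Y\in\Sp$. By (K2), it is positive if $X=A$ and $Y$ belongs to the closure of $K\setminus B(A,r)$ in the compactification. This closure is the intersection of the closures of $K_\delta\setminus B(A,r)$, $\delta>0$. By compactness, after decreasing $c_A$, there is $\delta_A\in(0,r)$ such that
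$$
T(X,Y)\ge c_A|Y-X|^2\quad\mbox{ whenever }X\in B(A,\delta_A)\ ,\ Y\in K_{\delta_A}\ .
$$
Cover $K\cap\Sp$ by finitely many balls $B(A,\delta_A)$. Take $\delta$ smaller than these $\delta_A$ and so small that the balls cover $K_\delta\cap\Sp$, and let $2c$ be the least of the corresponding $c_A$. This proves the first inequality in \eqref{support}. It gives $S_X(0)\le-c$. The polynomials $S_X$, $|X|=1$, have uniformly bounded coefficients, so that $S_X(Y)\le-c+C|Y|+C|Y|^2\le b|Y|^2$ for a suitable $b$.
\epf

\noindent{\it Proof of Proposition~\ref{integrand}.}
Take $\delta,c,b$ from Lemma~\ref{near}, and $G_0$ from Lemma~\ref{far} applied with $\delta/2$. If $\Lambda$ is large, the $c$-polyconvex function $G:=\Lambda G_0+c|\cdot|^2$ satisfies
\begin{equation}\label{G}
G\le-|\cdot|^2\ \mbox{ on }K\ ,\qquad G\ge(b+1)|\cdot|^2\ \mbox{ outside }K_{\delta/2}\ .
\end{equation}
Define
$$
F_\infty(Y):=\begin{cases}\mu(P(Y),G(Y),|Y|^2)&\mbox{if }Y\in K_\delta\ ,\\ G(Y)&\mbox{if }Y\notin K_{\delta/2}\ .\end{cases}
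$$
The two formulas agree on the overlap by \eqref{mu} and \eqref{G}, because $P(Y)=S_Y(Y)\le b|Y|^2$ there. Hence $F_\infty$ is homogeneous, smooth away from $0$, nonnegative, and zero on $K$. We claim that
\begin{equation}\label{sup}
F_\infty(Y)=\sup_{X\in K_\delta\setminus\{0\}}\mu(S_X(Y),G(Y),|Y|^2)\ .
\end{equation}
If $Y\in K_\delta\setminus\{0\}$, each term is at most $F_\infty(Y)$ by \eqref{support}, with equality for $X=Y$. If $Y\notin K_{\delta/2}$ or $Y=0$, each term equals $G(Y)$. This proves \eqref{sup}.

Now $S_X-c|\cdot|^2$ is an affine function of $M(Y)$. Its constant term is at most $-c|X|^2$, its coefficient of $Y$ is $O(|X|)$, and its coefficients of the minors belong to a finite set. So these affine functions are locally uniformly bounded from above on $\R^d$. By Lemma~\ref{glue} and \eqref{sup}, $F_\infty$ is $c$-polyconvex.

It remains to remove the singularity at the origin. Let $N$ be a multiple of $N_0$ with $N\ge(c+2)|\cdot|^2$ on $K$, and put
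$$
\tilde F(Y,t):=\mu\big(F_\infty(Y),\ 2t^2+c|Y|^2-N(Y),\ t^2+|Y|^2\big)\ ,\qquad F(Y):=\tilde F(Y,1)\ .
$$
Near a point $(0,t)$ with $t\ne0$, the function $\tilde F$ coincides with the second argument of $\mu$. Thus $\tilde F$ is smooth away from $(0,0)$ and homogeneous in $(Y,t)$. It follows that $F$ is smooth and has bounded second derivatives. It is $c$-polyconvex by Lemma~\ref{glue}. By \eqref{mu}, $F\ge F_\infty\ge0$ and $F\ge c|\cdot|^2-N$. Finally, if $Y\in K$ and $|Y|\ge2$, then $2+c|Y|^2-N(Y)\le-1-|Y|^2$, whence $F(Y)=F_\infty(Y)=0$.
\epf

\section{A rigid cone of self-similar gradients}\label{sec:cone}

Fix $J\ge1$, $0<\lambda<1$, and maps $\phi_j(\zeta):=\lambda\zeta+b_j$ of $\R^n$, $1\le j\le J$, such that the balls $\phi_j(\bar B_2)$ are pairwise disjoint subsets of $B_{1/2}$. Fix also weights $w_j\ge1$ with
\begin{equation}\label{theta}
\vartheta:=\lambda^n\sum_{j=1}^Jw_j^2<1\ .
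\end{equation}
The gradient of our minimizer will be amplified by $w_j$ on passing to the $j$-th ball. If $J=1$ and $w_1=\lambda^{-\gamma}$, then \eqref{theta} says that $\gamma<n/2$, and $\vartheta=1$ corresponds to \eqref{conc}.

We put
$$
\cC:=B_2\setminus\bar B_{1/2}\ ,\qquad E:=B_2\setminus\bigcup_j\phi_j(\bar B_{1/2})\ ,\qquad Z:=\bar B_1\setminus\bigcup_j\phi_j(B_1)\ .
$$
The open set $E$ contains the compact set $Z$ and the pairwise disjoint collars $\cC,\phi_1(\cC),\dots,\phi_J(\cC)$. Choose increasing affine maps $\psi_j:\R\to\R$ such that the intervals $\psi_j([-1,1])$ are pairwise disjoint subsets of $(-\frac12,\frac12)$. Let $\cM$ be obtained from $E\times(-1,1)\times(0,+\infty)$ by the identifications
\begin{equation}\label{ident}
(\phi_j(\zeta),y,a)\sim(\zeta,\psi_j(y),w_ja)\ ,\qquad\zeta\in\cC\ .
\end{equation}
Let $\cB$ be obtained from $E\times(-1,1)$ in the same way, omitting the amplitude $a$, and let $\pi:\cM\to\cB$ be the projection. The variable $y$ will record the sequence of balls through which a point has been reached.

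Both quotients are smooth Hausdorff manifolds. Indeed, we glue disjoint open sets by diffeomorphisms, so every class has at most two points. The relation is closed because $\zeta\in\bar\cC$ and $\zeta,\phi_j(\zeta)\in E$ imply $\zeta\in\cC$. The sets
$$
E_1:=B_2\setminus\bigcup_j\phi_j(\bar B_2)\ ,\qquad E_2:=B_{1/2}\setminus\bigcup_j\phi_j(\bar B_{1/2})
$$
cover $E$, and $U_i:=E_i\times(-1,1)$, $i=1,2$, contains no two equivalent points. We regard $U_1,U_2$ as charts covering $\cB$. We denote by $\cB_0\subset\cB$ the compact image of $Z\times[-\frac12,\frac12]$.

Let $\cA$ be the space of smooth $f:E\times(-1,1)\to\R$, and $\cV$ the space of smooth $V:E\times(-1,1)\to\R^n$, such that
\begin{equation}\label{spaces}
f(\phi_j(\zeta),y)=\lambda w_j\,f(\zeta,\psi_j(y))\ ,\qquad V(\phi_j(\zeta),y)=\lambda w_j^2\,V(\zeta,\psi_j(y))\qquad\mbox{for }\zeta\in\cC\ .
\end{equation}
In this section $\nabla$ and $\dv$ act on $\zeta$ only. By \eqref{ident} and \eqref{spaces}, $a\nabla f$ and $a^2\dv V$ are well defined on $\cM$. Elements of $\cA$ and $\cV$ are sections of vector bundles over $\cB$. In particular, their supports are subsets of $\cB$, and they can be multiplied by smooth functions on $\cB$. A smooth function or field with compact support in a chart $U_i$ defines an element of $\cA$ or $\cV$, respectively, which vanishes outside $U_i$.

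\begin{proposition}\label{cone}
There are $m_0$, depending only on $n$, and $f\in\cA^{m_0}$ with a positive first component such that $\Gamma:=a\nabla f:\cM\to\R^{m_0\times n}$ does not vanish on $\pi^{-1}(\cB_0)$ and
$$
K:=\{0\}\cup\Gamma(\pi^{-1}(\cB_0))
$$
is a rigid cone.
\end{proposition}

We start with two lemmas. The first one is the only place in this section where \eqref{theta} is used.

\begin{lemma}\label{flux}
There is $V\in\cV$, independent of $y$, with $\dv V>0$ everywhere. Moreover, with $L:=2(7n)^n$, there are open sets $O_1,\dots,O_L$ covering $\cB_0$, compact sets $R_l\supset O_l$, each contained in a chart $U_{i(l)}$, and fields $V_l\in\cV$ such that
\begin{equation}\label{Vl}
V_l=0\ \mbox{ near }\bar O_l\ ,\qquad\dv V_l\ge0\ \mbox{ everywhere}\ ,\qquad\dv V_l>0\ \mbox{ outside }R_l\ .
\end{equation}
\end{lemma}

\pf
For $\varepsilon>0$ and $\zeta$ near $\bar\cC$ set $V(\zeta):=|\zeta|^{\varepsilon-n}\zeta$ and $V(\phi_j(\zeta)):=\lambda w_j^2V(\zeta)$. The divergence of this field is positive, and its outward flux through the boundary of the connected set $B_{1/2}\setminus\bigcup_j\phi_j(\bar B_2)$ equals
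$$
{\cal H}^{n-1}(\partial B_1)\,(2^{-\varepsilon}-2^{\varepsilon}\vartheta)\ .
$$
By \eqref{theta}, this is positive for small $\varepsilon$. Lemma~\ref{div} in the Appendix extends $V$ from the collars to $E$ with $\dv V>0$. Clearly, $V\in\cV$.

Write $Z=Z_1\cup Z_2$ with compact $Z_i\subset E_i$, and take $\delta>0$ less than $\frac14\dist(Z_i,\R^n\setminus E_i)$ for $i=1,2$. The balls $B(p,\delta)$ with $p\in\frac\delta n\Z^n$ and $\dist(p,Z_i)<\delta$ cover $Z_i$. Divide their centers into $(7n)^n$ classes modulo $7\delta\Z^n$. Doing so for $i=1,2$, we get $L$ finite sets $\Pi_l$ with associated indices $i(l)$. For fixed $l$, the balls $\bar B(p,3\delta)$, $p\in\Pi_l$, are pairwise disjoint subsets of $E_{i(l)}$. In the chart $U_{i(l)}$ define
$$
O_l:=\bigcup_{p\in\Pi_l}B(p,\delta)\times\big(-\tfrac35,\tfrac35\big)\ ,\qquad R_l:=\bigcup_{p\in\Pi_l}\bar B(p,3\delta)\times\big[-\tfrac45,\tfrac45\big]\ .
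$$
Apply Lemma~\ref{div} in each annulus $B(p,3\delta)\setminus\bar B(p,2\delta)$, $p\in\Pi_l$, to a field which is zero near the inner sphere and equals $V$ near the outer one. The flux is $\int_{B(p,3\delta)}\dv V\md\zeta>0$. We obtain a smooth field $V'$ on $E_{i(l)}$ with $\dv V'\ge0$ which vanishes in the balls $B(p,2\delta)$ and equals $V$ outside the balls $B(p,3\delta)$. Let $\chi\in C_c^\infty((-\frac45,\frac45);[0,1])$ be equal to $1$ near $[-\frac35,\frac35]$. The field $\chi(y)(V'-V)$ is supported in $R_l$, so it defines an element of $\cV$. Adding it to $V$, we get $V_l$ satisfying \eqref{Vl}.
\epf

The next lemma turns divergences into minors.

\begin{lemma}\label{minors}
Let $W\in\cV$ have compact support in an open set $O\subset U_i$. Then there are $h,\tilde h\in\cA^n$ with compact supports in $O$ such that $\sigma(a\nabla h,a\nabla\tilde h)=a^2\dv W$ on $\cM$.
\end{lemma}

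\pf
In the chart $U_i$ put $h:=W/(n-1)$ and $\tilde h:=\theta\zeta$, where $\theta\in C^\infty_c(O)$ equals $1$ near the support of $W$. On this support the identity follows from \eqref{sigma}. Elsewhere both sides vanish.
\epf

\noindent{\it Proof of Proposition~\ref{cone}.}
The proof is divided into three steps.

\smallskip
\noindent
(i) {\it The components of $f$.} The first component is a positive smooth function of $\zeta\in E$ which equals $1$ on $\cC$ and $\lambda w_j$ on $\phi_j(\cC)$. The remaining ones form three groups.

a/ Take $\chi_l\in C_c^\infty(O_l)$ with $\sum_l\chi_l=1$ near $\cB_0$. For each $l$ include the $2n$ functions given by Lemma~\ref{minors} for $W=\chi_lV$ and $O=O_l$. We obtain null Lagrangians $N_l$ on $\R^{m_0\times n}$ such that $N_l$ involves only components supported in $O_l$, and
\begin{equation}\label{N0}
N_0:=\sum_{l=1}^LN_l\quad\mbox{ satisfies }\quad N_0(\Gamma)=a^2\dv V>0\ \mbox{ on }\pi^{-1}(\cB_0)\ .
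\end{equation}

b/ Take $\hat\chi_i\in C_c^\infty(U_i)$ with $\hat\chi_1+\hat\chi_2=1$ near $\cB_0$. For each $l$ and $i$ include the $2n$ functions given by Lemma~\ref{minors} for $W=\hat\chi_iV_l$ and $O=U_i\setminus\bar O_l$. Summing over $i$, we obtain a null Lagrangian $D_l$ which involves only components supported outside $\bar O_l$ and satisfies
\begin{equation}\label{Dl}
D_l(\Gamma)=a^2\dv V_l\ \mbox{ on }\pi^{-1}(\cB_0)\ .
\end{equation}

c/ For $i=1,2$ take $\theta_i\in C_c^\infty(U_i)$ equal to $1$ on an open set $\cG_i$ which contains all $R_l$ with $i(l)=i$. Include the $3n$ functions given in the chart $U_i$ by $\theta_i\,(\zeta,\kappa(\zeta),y\zeta)$. For $Y\in\R^{m_0\times n}$ let $Y^{[i]}$ be the triple of $n\times n$ blocks formed by the corresponding rows, and let $Q_i(Y)$ be the sum of $\sigma$ over these three blocks. On $\pi^{-1}(\cG_i)$ we have
\begin{equation}\label{coord}
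\Gamma^{[i]}=\big(a\Id,\ a\nabla\kappa(\zeta),\ ay\Id\big)\in\co^3\ .
\end{equation}
By \eqref{kappa}, $\Gamma^{[i]}$ is an injective immersion of $\pi^{-1}(\cG_i)$ which omits $0$. By \eqref{sigma},
\begin{equation}\label{Q}
Q_i(Y)\ge|Y^{[i]}|^2\quad\mbox{ whenever }Y^{[i]}\in\co^3\ .
\end{equation}

Altogether, $m_0=1+6nL+6n$. As $\cG_1\cup\cG_2\supset\cB_0$, the map $\Gamma$ is a nonvanishing immersion near $\pi^{-1}(\cB_0)$. It is linear in $a$ and $\cB_0$ is compact, so $K$ is a closed cone.

\smallskip
\noindent
(ii) {\it Conditions (K1) and (K2).} Let $A=\Gamma(z)$ with $\pi(z)\in\cB_0\cap O_l$, and let $i:=i(l)$. We show that
$$
N_A:=Q_i+\Lambda D_l
$$
satisfies (K2) if $\Lambda$ is large. The rows involved in $D_l$ vanish identically near $z$. Hence $D_l(Y-A)=D_l(Y)$ for every $Y$, and $D_l=0$ on the range of ${\rm d}\Gamma(z)$. By \eqref{coord} and \eqref{Q}, $N_A$ is positive definite on this range. In particular, $N_A(-A)=Q_i(A)>0$, which settles the vertex of $K-A$.

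Let now $B=\Gamma(z')$ with $\pi(z')\in\cB_0$ and $z'\ne z$. If $\pi(z')\in\cG_i$, then $D_l(B)\ge0$ by \eqref{Vl} and \eqref{Dl}, and therefore
$$
N_A(B-A)\ge|B^{[i]}-A^{[i]}|^2>0\ ,\qquad N_A(B)\ge|B^{[i]}|^2>0\ .
$$
Otherwise $\pi(z')$ lies in the compact set $\cB_0\setminus\cG_i$, which does not meet $R_l$. There $D_l(B)\ge c_0|B|^2$ with $c_0>0$ independent of $z'$. Thus, with a constant $C$ independent of $z'$ and $\Lambda$,
$$
N_A(B-A)\ge Q_i(A)-C|B|+(\Lambda c_0-C)|B|^2\ ,\qquad N_A(B)\ge(\Lambda c_0-C)|B|^2\ .
$$
Both right-hand sides are positive for all $B\ne0$ if $\Lambda$ is large.

We have also shown that $\Gamma$ is injective on $\pi^{-1}(\cB_0)$. Hence $\Gamma/|\Gamma|$ induces an immersion of a neighborhood of $\cB_0$ into $\Sp$ which is injective on the compact set $\cB_0$. It therefore embeds a smaller open neighborhood $\cB'$ of $\cB_0$. The cone $\Sigma:=\Gamma(\pi^{-1}(\cB'))$ satisfies (K1), and $T_A\Sigma$ is the range of ${\rm d}\Gamma(z)$. This completes the proof of (K2) as well.

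\smallskip
\noindent
(iii) {\it Condition (K3).} Let $M(X)$ be the barycenter of a DiPerna--Majda pair $(\nu,\nu^\infty)$ on $K$. If $N_0(X)=0$, then \eqref{bary} and \eqref{N0} give $\nu=\delta_0$, so that $X=0\in K$.

Otherwise $N_l(X)\ne0$ for some $l$. Then $X$ has two linearly independent rows $\xi_1,\xi_2\in\R^n$ which correspond to components of $f$ supported in $O_l$. Let $\xi$ be a row of $X$ corresponding to a component supported outside $\bar O_l$. Since the supports are disjoint, every minor formed from this row and one of the former two vanishes identically on $K$. By \eqref{bary}, it vanishes at $X$. Thus $\xi$ is parallel to both $\xi_1$ and $\xi_2$, i.e., $\xi=0$. It follows that $D_l(X)=0$. In view of \eqref{bary}, \eqref{Vl}, and \eqref{Dl}, both $\nu$ and $\nu^\infty$ are carried by
$$
K^l:=\{0\}\cup\Gamma(\pi^{-1}(\cB_0\cap R_l))\ .
$$
Let $i:=i(l)$. By \eqref{coord}, the map $Y\mapsto Y^{[i]}$ is injective on $K^l$ and has values in $\co^3$ there. Hence also $X^{[i]}=\int Y^{[i]}\md\nu\in\co^3$. The second identity in \eqref{bary} for $Q_i$, together with \eqref{Q}, yields
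$$
\int|Y^{[i]}-X^{[i]}|^2\md\nu(Y)+\int|Y^{[i]}|^2\md\nu^\infty(Y)\le0\ .
$$
Therefore $\nu^\infty=0$ and $\nu$ is a Dirac mass. Its mean $X$ belongs to $K$.
\epf

\section{Proofs of Theorems~\ref{point}, \ref{cantor}, and \ref{dense}}

We keep the data of Section~\ref{sec:cone}. For a word $\bj=(j_1,\dots,j_k)$ of length $|\bj|=k\ge0$ put
$$
\phi_\bj:=\phi_{j_1}\circ\dots\circ\phi_{j_k}\ ,\qquad a_\bj:=w_{j_1}\cdots w_{j_k}\ ,\qquad y_\bj:=\psi_{j_k}\circ\dots\circ\psi_{j_1}(0)\in\big[-\tfrac12,\tfrac12\big]\ .
$$
Let $S:=\bigcap_k\bigcup_{|\bj|=k}\phi_\bj(\bar B_1)$. This is a compact subset of $B_{1/2}$, and it is a null set because $J\lambda^n\le\vartheta<1$. The sets $\phi_\bj(Z)$ cover $\bar\Omega\setminus S$. We have $S\subset\bigcup_j\phi_j(B_{1/2})$, and the balls $\phi_\bj(\bar B_2)$ with words of equal length are disjoint. Consequently,
\begin{equation}\label{dist}
\dist(\cdot,S)\approx\lambda^{|\bj|}\quad\mbox{ on }\phi_\bj(Z)\ .
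\end{equation}
Here and below the constants are independent of $\bj$. All three theorems are special cases of the following statement.

\begin{proposition}\label{general}
Let $m:=n+m_0$. There are a regular $F$ and $u=(\kappa,v)\in W^{1,2}(\Omega;\R^m)$, smooth in $\bar\Omega\setminus S$, such that $u$ is the unique minimizer of $I$ and
\begin{equation}\label{size}
|v|\approx\lambda^{|\bj|}a_\bj\ ,\qquad|\nabla v|\approx a_\bj\qquad\mbox{ on }\phi_\bj(Z)\ .
\end{equation}
\end{proposition}

\pf
Take $f$, $\Gamma$, and $K$ from Proposition~\ref{cone}, and define $v:B_2\setminus S\to\R^{m_0}$ by
$$
v(\phi_\bj(\zeta)):=\lambda^{|\bj|}a_\bj\,f(\zeta,y_\bj)\ ,\qquad\zeta\in E\ .
$$
Two different sets $\phi_\bj(E)$ meet only if one word is obtained from the other by appending a letter. Their intersection is then a collar, on which the two definitions agree by \eqref{spaces}. Hence $v$ is smooth, and for $\zeta\in Z$
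$$
\nabla v(\phi_\bj(\zeta))=\Gamma(\zeta,y_\bj,a_\bj)\in K\ .
$$
Since $f$ and $\nabla_\zeta f$ do not vanish on the compact set $Z\times[-\frac12,\frac12]$, we get \eqref{size}. As $a_\bj\ge1$ and $K$ is a cone, we may multiply $v$ by a constant so that
\begin{equation}\label{inK}
\nabla v\in K\cap\{|Y|\ge2\}\quad\mbox{ in }\bar\Omega\setminus S\ .
\end{equation}

Next we check that $v\in W^{1,2}(\Omega;\R^{m_0})$. Let $\eta$ be a smooth function which is zero on $B_{1/2}$ and equals $1$ near $\R^n\setminus B_1$. For $k\ge1$ let $v_k:=(\eta\circ\phi_\bj^{-1})v$ in the balls $\phi_\bj(B_1)$, $|\bj|=k$, and $v_k:=v$ elsewhere. These maps are smooth in $\bar\Omega$, coincide with $v$ near $\partial\Omega$, and converge to $v$ outside $S$. By \eqref{size}, $|\nabla v_k|\le Ca_\bj$ in $\phi_\bj(B_1)$ if $|\bj|=k$. So
$$
\int_\Omega|\nabla v_k|^2\md x\le C\sum_{|\bj|\le k}\lambda^{n|\bj|}a_\bj^2\le\frac{C}{1-\vartheta}\ ,
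$$
and $v$ is the weak limit of $v_k$ in $W^{1,2}$.

We turn to the integrand. Write $X=(X',Y)\in\R^{n\times n}\times\R^{m_0\times n}$, and let $F_1$ and $N$ be the function and the null Lagrangian given by Proposition~\ref{integrand} for $K$. By \eqref{sigma}, the quadratic form $\dist(X',\co)^2+\varepsilon\sigma(X')$ is positive definite for some $\varepsilon>0$. Hence $\dist(X',\co)^2+F_1(Y)$ is $c_1$-polyconvex for some $c_1>0$.

Let $H$ be the closure of $\nabla u(\bar\Omega\setminus S)$, where $u:=(\kappa,v)$. There is a smooth $P_1\ge0$ with zero set exactly $H$ and with $|D^2P_1|\le c_1$. Indeed, it suffices to add up countably many bump functions, positive on balls which exhaust the complement of $H$, with sufficiently small coefficients. Then
$$
F_2(X):=\dist(X',\co)^2+F_1(Y)+P_1(X)
$$
is nonnegative and $\frac{c_1}2$-polyconvex. The function $F(X):=F_2(X)+\varepsilon\sigma(X')+N(Y)$ is regular. As $F-F_2$ is a null Lagrangian, it suffices to show that $u$ is the unique minimizer of $\int_\Omega F_2(\nabla\,\cdot)\md x$.

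By \eqref{kappa} and \eqref{inK}, $F_2(\nabla u)=0$ almost everywhere, so $u$ is a minimizer. Let $\tilde u=(\tilde\kappa,\tilde v)$ be another one with the same trace. Then $F_2(\nabla\tilde u)=0$, i.e., $\nabla\tilde u\in H$ almost everywhere. In particular $\nabla\tilde\kappa\in\co$, and \eqref{sigma} gives
$$
\int_\Omega|\nabla(\tilde\kappa-\kappa)|^2\md x\le\int_\Omega\sigma(\nabla(\tilde\kappa-\kappa))\md x=0\ .
$$
Thus $\tilde\kappa=\kappa$. If $x\in\Omega\setminus S$, the only point of $H$ whose first block is $\nabla\kappa(x)$ is $\nabla u(x)$, because the linear map \eqref{kappa} is injective and $\nabla u$ is continuous at $x$. Hence $\nabla\tilde u=\nabla u$ almost everywhere, and $\tilde u=u$.
\epf

\noindent{\it Proof of Theorem~\ref{point}.}
Apply Proposition~\ref{general} with $J=1$, $b_1=0$, $\lambda=1/8$, and $w_1=\lambda^{-\gamma}$. Then $\vartheta=\lambda^{n-2\gamma}<1$ and $S=\{0\}$. By \eqref{dist} and \eqref{size}, $|v|\approx|x|^{1-\gamma}$ and $|\nabla v|\approx|x|^{-\gamma}$. The same holds for $u$, since $|\kappa|\le|x|^2$ and $\nabla\kappa$ is bounded. For (i) take $1<\gamma<n/2$, for (ii) take $1-\alpha<\gamma<1$, and for (iii) take $n/q\le\gamma<n/2$.
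\epf

\noindent{\it Proof of Theorem~\ref{cantor}.}
Let $J\ge2$ be large and $\lambda:=J^{-1/s}$. As $J\lambda^n=\lambda^{n-s}\to0$ for $J\to\infty$, we can place $J$ disjoint closed balls of radius $2\lambda$ in $B_{1/2}$. The set $S$ is self-similar with disjoint pieces, so its Hausdorff dimension is $\log J/\log(1/\lambda)=s$ by \cite{hutchinson}. Take $w_j:=\lambda^{-\gamma}$ for all $j$. Then $\vartheta=\lambda^{n-s-2\gamma}<1$, and the assertion follows from Proposition~\ref{general} and \eqref{dist}. The bounded terms $\kappa$ and $\nabla\kappa$ do not affect the estimates because $\gamma>1$.
\epf

\noindent{\it Proof of Theorem~\ref{dense}.}
Choose $J$, $\lambda$, and the balls as in the previous proof, which requires only $0<s<n$. Put $w_1:=2/\lambda$ and $w_j:=1$ for $j\ge2$. Since $n\ge3$,
$$
\vartheta\le4\lambda^{n-2}+\lambda^{n-s}<1
$$
if $J$ is large, and Proposition~\ref{general} applies. Every neighborhood of a point of $S$ contains some ball $\phi_\bj(\bar B_1)$. If $\bj'$ is obtained by appending $k$ letters $1$ to $\bj$, then $\phi_{\bj'}(Z)$ is a subset of this ball of positive measure, and $|v|\approx2^k\lambda^{|\bj|}a_\bj$ on it by \eqref{size}. Letting $k\to\infty$, we see that $u$ is essentially unbounded in the neighborhood.
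\epf

\appendix
\section{Appendix}

We use the following classical fact \cite{bogovskii}. If $U\subset\R^n$ is open and connected, and $g\in C_c^\infty(U)$ has zero integral, then $g=\dv W$ for some $W\in C_c^\infty(U;\R^n)$.

\begin{lemma}\label{div}
Let $U\subset\R^n$ be a bounded connected open set with a smooth boundary. Let $V_0$ be a smooth vector field near $\partial U$ with $\dv V_0\ge0$ and with a positive total outward flux through $\partial U$. Then there is a smooth field $V$ near $\bar U$ such that $V=V_0$ near $\partial U$ and $\dv V\ge0$ in $U$. If $\dv V_0>0$ near $\partial U$, then $\dv V>0$ in $U$.
\end{lemma}

\pf
After multiplying by a cut-off function, we may assume that $V_0$ is smooth near $\bar U$ and that the sign condition holds near $\partial U$. The flux is $\Phi:=\int_U\dv V_0\md x>0$. Let $\chi\in C_c^\infty(U;[0,1])$ be equal to $1$ outside a boundary layer. We take the layer so thin that the sign condition holds in it and $\int_U(1-\chi)\dv V_0\md x<\Phi$. Choose $t>0$ such that $g:=(1-\chi)\dv V_0+t\chi$ has the integral $\Phi$ over $U$. Then $g\ge0$, and $g>0$ if $\dv V_0>0$ in the layer. The function $g-\dv V_0$ belongs to $C_c^\infty(U)$ and has zero integral, so it equals $\dv W$ with $W\in C_c^\infty(U;\R^n)$. We put $V:=V_0+W$.
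\epf

\end{document}
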